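# Universal jump and essential singularity for inverse-square percolation on ℤ

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the critical behaviour of percolation on ℤ with edge probabilities asymptotic to $\beta/|u-v|^2$. The Aizenman–Newman inequality $\beta\theta^2\ge1$ is an equality at the critical point. At distance $t$ above this point, $\beta\theta^2-1\sim\mathcal A t^{2/3}$. At distance $t$ below it, the mean cluster size satisfies $\log\chi\sim\frac{2\pi}{\sqrt3\,\mathcal A}t^{-2/3}$. No parameter of the model is assumed small.

## 1. Introduction

Join $u,v\in\mathbb Z$ independently with probability $1-\exp(-w_t(|u-v|))$, where
$$w_t=w+th,\qquad w(n)=\beta_0n^{-2}+O(n^{-3}),\qquad h(n)=\beta'n^{-2}+O(n^{-3}).$$
We assume $\beta_0>0$, $w(n)>0$ for all $n$, $h\ge0$ and $h\not\equiv0$. Put $\beta=\beta_t=\beta_0+t\beta'$. Let $\theta_n(t)$ be the probability that $0$ is connected to the complement of $[-n,n]$, let $\theta=\lim_n\theta_n$, and let $\chi$ be the mean size of the cluster of $0$.

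We assume that $t=0$ is critical: $\theta(t)=0$ for $t<0$ and $\theta(t)>0$ for $t>0$. This covers the probabilities $1-\exp(-\beta/n^2)$, with $t=\beta-\beta_c$. It also covers the model of Marchetti, Sidoravicius and Vares [MSV], which has a separate nearest-neighbour probability $p\in(0,1)$, when either $p$ or $\beta$ is varied.

**Previous results.** Newman and Schulman [NS] proved that there is a phase transition. Aizenman and Newman [AN] proved that $\theta>0$ implies $\beta\theta^2\ge1$. The transition is therefore discontinuous, as Thouless [T] had predicted for the Ising chain. These results were extended to Ising and Potts chains in [ACCN, IN], and short proofs were given in [DGT]. Oriented percolation for $\beta>1$ and $p$ near $1$ was proved in [MSV].

The nature of the transition was predicted by the renormalization equations of Anderson, Yuval and Hamann [AYH] and Cardy [Ca]; see also [LM, GMDT]. For the $q$-state chain these equations give a jump that saturates the Aizenman–Newman bound, and a correlation length $\exp(c|t|^{-2/(q+2)})$. Percolation is the case $q=1$. The question of saturation is raised in [IN].

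For the Ising chain, recent preprints of Bhattacharya obtain the saturated jump [B1], and the critical logarithmic correction and a square-root cusp [B2]. They use tools specific to spins, and the estimates on the subcritical susceptibility stated there are lower bounds. An essential singularity for the planar XY model is announced in [O]. I know of no proof of any of these predictions for percolation, and of no proof of the essential singularity for any inverse-square chain.

**Theorem 1.** *There is $\mathcal A=\mathcal A(w,h)\in(0,\infty)$ such that:*

*(a) $\beta_0\,\theta(0)^2=1$.*

*(b) $\theta_n(0)-\theta(0)\sim\dfrac{\theta(0)}{4\log n}$ as $n\to\infty$.*

*(c) $\beta_t\,\theta(t)^2-1\sim\mathcal A\,t^{2/3}$ as $t\downarrow0$.*

*(d) $\log\chi(-t)\sim\dfrac{2\pi}{\sqrt3\,\mathcal A}\,t^{-2/3}$ as $t\downarrow0$.*

*In particular, $(\beta_t\theta(t)^2-1)\log\chi(-t)\to2\pi/\sqrt3$ for every $w$ and $h$.*

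The theorem concerns ordinary connectivity. We make no claim about oriented paths or about $q>1$.

**Method.** We define running couplings $x,y$ from the two-point function of the model with edges shorter than $L$. We prove that, in the variable $\log L$, they obey Cardy's equations
$$x'=-2y^2,\qquad y'=-xy-y^2,$$
with control of the errors and of their $t$-derivatives. Section 3 proves a local uniqueness estimate, which lets us start the flow with no smallness assumption. Sections 4 and 5 derive the flow. Section 6 gives a criterion for subcriticality, and Section 7 solves the flow.

The principle that a long edge matters only when both ends lie in large clusters is from [AN]. Crossings by short edges are used as in [DGT]. Step 3 of Lemma 4 adapts the fluctuation argument of [AKN]; compare [Ce, H].

## 2. Notation

Constants $c,C$ depend only on $w,h$ unless stated otherwise. We take $|t|$ small, so that $w_t(n)\asymp n^{-2}$ and $h\le Cw_t$. A dot denotes $\partial_t$. Integer parts are usually omitted. Put $\theta_*=\theta(0)$. By [AN] and the right-continuity of $\theta$,
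$$\beta_t\theta(t)^2\ge1\qquad(t\ge0).\tag{1}$$

Each edge of length $n$ carries a Poisson$(w_t(n))$ number of *links*, and is open if it carries one. Each link has an independent *size*, uniform on $[n,n+1]$. Let $\omega$ be the set of links, $\omega_s$ the links of size at most $s$, and $\omega|_V$ the links with both ends in $V$. We use the Harris and BK inequalities and the Russo and Mecke formulas.

Let $B(z,r)=[z-r,z+r]$. A *cluster of $V$* is a component of the configuration restricted to $V$. It *escapes* $V$, and so does each of its points, if a link joins it to $V^c$. A path *crosses* $[a,b]$ if it joins $(-\infty,a]$ to $[b,\infty)$. An edge or link *covers* whatever lies between its ends.

For $k\ge1$, with probability at least $e^{-Ck}$ no link of size greater than $s$ touches a given interval of length $ks$. This event is independent of $\omega_s$. Define
$$b_s=\sup_{k\ge1}k^{-1}P(\omega_s\text{ does not cross }[0,ks]).$$
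Then $b_{s'}\le(s'/s)b_s$ for $s'\ge s$.

**Lemma 2.** *At $t=0$, $b_s\to0$ as $s\to\infty$.*

*Proof.* Fix $k$. Suppose that $\omega_s$ crosses neither of $\pm[s,(k+1)s]$, and that no larger link touches $B(0,(k+1)s)$. Then $B(0,s)$ meets no infinite cluster. By (1) and ergodicity, this has probability tending to $0$. By Harris' inequality, its probability is at least $e^{-Ck}P(\omega_s\text{ does not cross }[0,ks])^2$. ∎

## 3. Gates

A point $z$ is an *$s$-gate* if every path of $\omega_s$ crossing $B(z,2s)$ meets the cluster of $z$ in $\omega_s|_{B(z,s)}$. This depends only on $\omega_s|_{B(z,3s)}$.

**Proposition 3.** *There are $\delta_0\in(0,\theta_*/2)$ and $t_0,s_0,c>0$ such that $P(0\text{ is an }s\text{-gate})\ge c$ whenever $|t|\le t_0$, $s\ge s_0$ and $\theta_s\ge\theta_*-\delta_0$.*

Given $\alpha$ and $A$, call a cluster of $B(z,Ad)$ *anchored* if it contains a cluster of $B(z,d)$ of diameter at least $\alpha d$. Let $V(z,d)$ be the event that $B(z,Ad)$ has two escaping anchored clusters.

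**Lemma 4.** *For every $c_0>0$ and every sufficiently small $\alpha>0$, there is $A\ge100$ with the following property. If $0$ escapes $B(0,s)$ in $\omega_s$ with probability at least $c_0$, then in $\omega_s$ we have $P(V(0,d))\le\alpha$ for all $0<d\le s/100$.*

*Proof.* Work in $\omega_s$. Let $k\ge1/\alpha$ be a large integer and $A=k^{100}$. The claim is trivial for $d<1$. We assume it at all scales up to $d/2$ and prove it at $d$.

*Hubs.* For $\varrho\le\min(s,Ad/2)$, call $z$ a $\varrho$-hub if every escaping cluster of $B(z,\varrho)$ that meets $B(z,\alpha\varrho/A)$ contains $z$. Put $d'=\varrho/A$. If $\alpha d'<1$, every point is a hub. Otherwise the clusters in question are anchored at scale $d'$, unless a link joins $B(z,2\alpha d')$ to $B(z,d')^c$. Such a link has probability at most $C\alpha$. If there is none, $z$ escapes, and $V(z,d')$ fails, then $z$ is a hub. So $z$ is a hub with probability at least $c_0-C\alpha\ge c_0/2$.

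*Screens.* Let $k^3\le D\le Ad$ and $\varrho=\min(D,s)/k^3$. Take $k$ equally spaced *candidates* in each of $\pm[D,2D]$. The screen at scale $D$ *succeeds* if some candidate on each side is a $\varrho$-hub.

Links between the $\varrho$-balls of different candidates have total weight at most $Ck^{-3}$. Ignoring them makes the hub events independent and more likely. So the screen fails with probability at most $Ck^{-3}$.

We mark all candidates. We also mark $u\in B(0,2D)$ if there are a link $\{u,v\}$ and a positive candidate $z$ with $u<z-\alpha\varrho/A$ and $v\ge z$, and symmetrically on the left. The number $H$ of marks is at most $2k$ plus a Poisson variable of mean at most $Ck\log k$.

On success, every point of $B(0,D/2)$ that escapes $B(0,3D)$ is connected within $B(0,3D)$ to a mark. Indeed, let $z_\pm$ be hubs, and let $\{u,v\}$ be the link by which an escaping path first leaves $(z_-,z_+)$. Either this link marks $u$, or the hub property connects $u$ to $z_-$ or $z_+$.

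*Step 1.* For $D\le Ad$,
$$P\big(0\text{ escapes }B(0,4D)\text{ and its cluster there has at most }D/k^4\text{ points}\big)\le Ck^{-3}\log k.\tag{2}$$
The event is empty if $D<k^4$. Otherwise, on success of the screen at scale $D$, the translated event holds for at most $HD/k^4$ points of $B(0,D/2)$. Taking expectations gives (2).

*Step 2.* Put $f=\alpha d/(12k^4)$. We claim that, except with probability $Ck^{-2}\log^2k$, each escaping anchored cluster of $B(0,Ad)$ contains a cluster of $B(0,10d)$ with at least $f$ points.

This is trivial if $f\le1$. Otherwise use the screen at scale $2d$. It connects the anchor to a mark $u$, without using the link, if any, that marks $u$. So $u$ escapes $B(u,\alpha d/3)$ without that link. Apply (2) to every mark, using the Mecke formula.

*Step 3.* Let $V'(z)$ be the event that two escaping clusters of $B(z,Ad)$ each contain a cluster of $B(z,10d)$ with at least $f$ points. Use the screen at scale $D=Ad/4$. Let $\mathcal E$ be the set of edges inside $B(0,D/2)$ with length in $[f/4,20d]$. Its total weight $W$ is at most $CD/f\le CAk^5$. The marks are independent of the links on $\mathcal E$.

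Let $F$ be the indicator that two given points are connected within $B(0,3D)$. Then
$$\sum_{e\in\mathcal E}w_t(e)\,E[F(\omega+e)-F(\omega)]=\operatorname{Cov}(F,\text{number of links on }\mathcal E)\le\sqrt W.$$
Suppose the screen succeeds and $V'(z)$ holds, with $z\in B(0,D/4)$. The two sets in $V'(z)$ then lie in different clusters of $B(0,3D)$, each containing a mark. At least $f^2/2$ edges of $\mathcal E$ join the two sets, with total weight at least $cf^2/d^2\ge ck^{-10}$. Summing over $cA$ disjoint balls $B(z,10d)$ gives
$$cAk^{-10}\big(P(V'(0))-Ck^{-3}\big)\le E[H^2]\sqrt W\le Ck^3(Ak^5)^{1/2}.$$
Hence $P(V'(0))\le Ck^{-3}$. With Step 2, $P(V(0,d))\le Ck^{-2}\log^2k\le\alpha$ for large $k$. ∎

*Proof of Proposition 3.* Let $c_0=\theta_*/2$. Let $c_1>0$ be a lower bound, for all large $d$, on the probability that no link of size in $(d/10,100d]$ touches $B(0,100d)$. Fix a small $\alpha\le c_0c_1/2$, take $A$ from Lemma 4, and put $d=s/A$.

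Let $E$ be the event that $0$ escapes $B(0,s)$ in $\omega_{d/10}$. For $n\le s$, forbidding the larger links that touch $B(0,s)$ gives
$$P(E)\ge\theta_n-Cn/d-e^{CA}(\theta_n-\theta_s).$$
Choose $\delta_0$ small, then $n$ and $t_0$ so that $\theta_n\le\theta_*+\delta_0$, and then $s_0$ large. This gives $P(E)\ge c_0$.

Apply Lemma 4 to $\omega_{100d}$. With probability at least $c_0c_1/2$, the event $E$ holds, $V(0,d)$ fails, and no link of size in $(d/10,100d]$ touches $B(0,100d)$. Independently, with probability at least $e^{-CA}$, no link larger than $100d$ touches $B(0,s)$.

On these events, a path of $\omega_s$ crossing $B(0,2s)$ traverses $B(0,d)$ in steps of length at most $d/10$. So it meets an escaping anchored cluster. The cluster of $0$ is the only one. ∎

## 4. The flow: statement and tools

### 4.1 Statement

Let $\tau_s(n)=P(0\leftrightarrow n\text{ in }\omega_s)$. This is $C^1$ in $t$, since clusters of $\omega_s$ have exponential tails. For $L$ a power of $2$, define
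$$x_L=\beta\,\frac{\tau_L(L)^2}{\tau_L(2L)}-1,\qquad y_L=\frac1{\mathrm e}\log\frac{\tau_L(L)}{\tau_L(2L)},$$
where $\mathrm e=2.718\ldots$

If $v\in B(u,d)$, let $\mathrm{Piv}(u,v;d)$ be the event that $u$ and $v$ lie in different escaping clusters of $B(u,d)$ in $\omega$. Otherwise let it be the sure event. It decreases with $d$. Put
$$\pi_d=d\sum_{n\ge1}h(n)P(\mathrm{Piv}(0,n;d)),\qquad \Delta_L=\max_{L'=2,4,\dots,L}\max\{1,\pi_{L'},|\dot x_{L'}|,|\dot y_{L'}|\}.$$

For small $\epsilon$, put $\lambda=\log(1/\epsilon)$. The hypothesis $\mathcal H(L,\epsilon)$ is
$$L\ge e^{2\lambda^6},\qquad\theta_{2L}\ge\theta_*-\delta_0,\qquad b_s\le\epsilon\ \text{ for }Le^{-\lambda^6}\le s\le L.$$
It remains true when $\epsilon$ is increased.

Put $N=(\epsilon^{-1}+\log L)\Delta_L$. At a given value of $t$ we write
$$f=\mathcal O(a)\quad\text{if}\quad|f|\le\lambda^Ca\ \text{ and }\ |\dot f|\le\lambda^CaN.$$
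Thus every $\mathcal O$-estimate includes a bound on the derivative, and $\mathcal O(a)\mathcal O(a')=\mathcal O(aa')$. A quantity is *negligible* if it is $\mathcal O(e^{-c\lambda^2})$. We write $\approx$ for equality up to a negligible quantity.

**Proposition 5.** *There are constants $\epsilon_0>0$ and $A_1$, a power of $2$, such that the following holds. Assume $|t|\le t_0$, $\epsilon\le\epsilon_0$ and $\mathcal H(L,\epsilon)$. Write $x=x_L$ and $y=y_L$.*

*(i) We have $-\lambda^C\epsilon^2\le y\le\lambda^C\epsilon$, $\ b_L\le\lambda^C(|y|+\epsilon^2)$ and $\chi\ge cL$. For $L\le n\le4L$, $|\beta\theta_n^2-1-x|\le\lambda^C\epsilon^2$.*

*(ii) We have $x_{2L}=x+\mathcal O(\epsilon^2)$ and $y_{2L}=2^{-x}y+\mathcal O(\epsilon^2)$.*

*(iii) If $|x|\le\epsilon^{2/3}$, then*
$$x_{2L}=x-2y^2\log2+\mathcal O(\epsilon^{2.01}),\qquad y_{2L}=y-(xy+y^2)\log2+\mathcal O(\epsilon^{2.01}).$$

*(iv) We have $\pi_{A_1L}\le\frac12\pi_{A_1L/16}+C(1+|\dot x|+|\dot y|)+\lambda^C\epsilon^2N$. At $t=0$, $\dot x\ge c-\lambda^C\epsilon^2N$.*

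We assume these hypotheses until the end of Section 5. Put
$$\Lambda=e^{\lambda^5},\qquad R=L/\Lambda,\qquad r=L/\Lambda^2,\qquad r_0=L/\Lambda^3.$$
A point $z$ is *core* if it escapes $B(z,r)$ in $\omega_R$. Let $\vartheta$ be the probability of this event, and put $K=\beta\vartheta^2$. We have $0\le\theta_r-\vartheta\le C/\Lambda$, so $c\le\vartheta\le1-c$. Points are *separated* if their mutual distances are at least $3R$. Separated points are core independently.

### 4.2 Safe events

**Seals.** Divide an interval of length $js$ into blocks of length $10s$. The interval is *$s$-sealed* if the centre of some block is an $s$-gate. For $s_0\le s\le2L$ and $j\ge10$, this fails with probability at most $e^{-cj}$.

All paths of $\omega_s$ crossing a sealed interval are connected inside it. Consequently, connections between points that lie between two sealed intervals never need links beyond those intervals.

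**Shields.** Let $a\in\{r_0,r\}$ and $\Gamma=e^{\lambda^2}$. We define a shield of scale $a$ centred at $0$; other centres are obtained by translation.

Write edges as $\{u,v\}$ with $|u|\le|v|$. A *jump* is an edge with $|u|\le a\Lambda$ and $|v|\ge\Gamma\max(|u|,a)$. The jumps have total weight at most $C\lambda^5/\Gamma$.

For $1\le i\le\lambda^2$, put $d_i=a\Gamma^{3i}$. Let $\mathcal E_i$ be the set of edges, other than jumps, with $|u|\le20d_i$ and $|v|>d_i$. These edges lie in the disjoint annuli $d_i/\Gamma<|\cdot|<20\Gamma d_i$. Let $C_i$ be the event that:

- exactly one link on $\mathcal E_i$ has size greater than $d_i$;
- this link joins $[-10d_i,-9d_i]$ to $[9d_i,10d_i]$;
- both its ends are $d_i$-gates.

The events $C_i$ are independent, and each has probability at least $c$. The *shield* holds if no jump is open and some $C_i$ occurs. It fails with probability at most $e^{-c\lambda^2}$.

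When it holds, a path from $B(0,d_i)$ to $B(0,20d_i)^c$ must use the special link or cross one of the two gates. So a shield centred at $z$ provides a connected subgraph of $\omega$ in $B(z,a\sqrt\Lambda)\setminus B(z,10a)$ that meets every path from $B(z,10a)$ to $B(z,a\sqrt\Lambda)^c$.

For $a=r$ this has two consequences. Deleting $B(z,r)$ changes no $\omega_s$-connection between points outside $B(z,R)$, for $s\ge R$. Also, if $z$ is not core, it is connected to nothing outside $B(z,r)$.

**Test functions.** Fix cutoffs $\epsilon L\le s'\le s\le2L$, with $s'=s$ if only one is needed. A *test function* is a function $F$, with $|F|\le1$, of finitely many events $\{z\text{ is core}\}$ and $\{z\leftrightarrow z'\text{ in }\mathcal G\}$. Each $\mathcal G$ is $\omega_s|_V$ or $\omega_{s'}\cup\omega_s|_V$, where $V$ is a finite union of possibly unbounded intervals.

Let $T$ consist of the points $z$ that appear, the points $z\pm r$, and the endpoints of the sets $V$. The *safe events* are the shields centred in $T$, and the sealing, for cutoff $s$ or $s'$, of an interval at least $\lambda^2$ times as long as that cutoff. Russo's formula gives
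$$|\partial_tEF|\le2\sum_{u<v}h(v-u)\,P(\text{a new link on }\{u,v\}\text{ changes }F).\tag{3}$$

**Lemma 6.** *Suppose $|T|+(s+\operatorname{diam}T)/s'\le Ck$.*

*(a) $EF=\mathcal O(k)$. If $F$ vanishes whenever a given interval of length $js$ is $s$-sealed, then $EF=\mathcal O(ke^{-cj})$.*

*(b) Let $k\le\epsilon^{-C}$. In estimating $EF$ and (3), one may assume at negligible cost that $\epsilon^{-C}$ given safe events hold, both before and after the link is added.*

*Proof.* Put $d(u)=\min(s',\operatorname{dist}(u,T))/10$. If the new link changes $F$, then $\mathrm{Piv}=\mathrm{Piv}(u,v;d(u))$ occurs. Moreover,
$$\sum_vh(v-u)P(\mathrm{Piv})\le\frac{C\Delta_L}{1+d(u)}.\tag{4}$$

Suppose $u$ is at distance $j's\ge\lambda^2s$ from the convex hull of $T$. A change then requires two different clusters to cross the middle third of the intervening interval. So this third is not sealed, an event independent of Piv. This gives an extra factor $e^{-cj'}$, and such $u$ contribute negligibly.

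For the other $u$, the sum of (4) is at most
$$CkN\ \text{ over }\operatorname{dist}(u,T)\le r_0/2,\qquad Ck\lambda^5\epsilon N\ \text{ over }\operatorname{dist}(u,T)>r_0/2.\tag{5}$$
This proves $EF=\mathcal O(k)$.

It remains to show that safe events are still likely given Piv. This event depends only on links touching $B=B(u,d(u))$. These links and the new link affect a bounded number of the independent trials in a seal or shield. New links on jumps contribute at most $C\lambda^5/\Gamma$ to (3).

Finally, consider open jumps touching $B$, when Piv is not the sure event. Each point of $B$ is at distance at least $|B|$ from the centre of the shield, so the jumps at that point have weight at most $C/(\Gamma|B|)$. Given $\omega|_B$, the clusters $S$ of $B$ escape independently, each with probability at least $c|S|/|B|$. Hence, given Piv, an open jump touches $B$ with probability at most $C/\Gamma$. ∎

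### 4.3 Cuts

Let $Z$ be a separated set. Its *pattern* in $\omega_s$ is the set of its core points, partitioned by connectivity in $\omega_s$. A *gap* is an interval between consecutive core points. A gap is a *cut* if its endpoints are not connected.

**Lemma 7.** *Let $\epsilon L\le s\le2L$ and $k\le1/\epsilon$. Let $Z$ be separated, with $|Z|\le k$ and $\operatorname{diam}Z\le ks$. All functions below are bounded by $1$.*

*(a) If $F$ depends on the pattern of $Y\subset Z$, and $\phi$ depends on which points of $Z\setminus Y$ are core, then $E[F\phi]\approx EF\,E\phi$.*

*(b) If $F$ depends on the pattern of $Z$ and vanishes unless there are at least $j$ cuts, where $0\le j\le3$, then $EF=\mathcal O(k^7\epsilon^j)$.*

*Proof.* (a) Compute the connections in $F$ with the balls $B(z,r)$, $z\in Z\setminus Y$, deleted. The resulting function is independent of $\phi$. It equals $F$ when these points have shields of scale $r$. Apply Lemma 6.

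(b) For $r\le p'-p\le Cks$, let $D(p,p')$ be the event that $\omega_s|_{[p+r_0,p'-r_0]}$ has no path from $B(p,10r_0)$ to $B(p',10r_0)$. We claim that
$$P(D(p,p'))\le\lambda^Ck\epsilon.\tag{6}$$
Choose $p+5r_0=u_0<\dots<u_m=p'-5r_0$ with
$$u_{i+1}-u_i\asymp\min(s,\operatorname{dist}(u_i,\{p,p'\})),$$
so that $m\le Ck\lambda^5$. Put $s_i=(u_{i+1}-u_i)/\lambda^3$. Suppose that each $[u_i,u_{i+2}]$ is crossed by $\omega_{s_i}$, and each $[u_i,u_{i+1}]$, $i\ge1$, is $\max(s_{i-1},s_i)$-sealed. Then the crossings join up and $D(p,p')$ fails. Each condition fails with probability at most $C\lambda^3\epsilon$, which proves (6).

Take $T=Z\cup(Z\pm r)$, and assume shields of scale $r_0$ at all its points. The shield at $p$ joins the paths arriving at $B(p,10r_0)$ from its two neighbours in $T$. It also joins them to $p$ if $p$ is core. So each cut contains consecutive points $p,p'$ of $T$ for which $D(p,p')$ occurs. These events are independent, and therefore $E|F|\le\lambda^C(k^2\epsilon)^j$.

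If a new link changes $F$, there are $j$ cuts before or after it is added. The events $D$ are decreasing, so $j$ of them occur before it is added. If $\operatorname{dist}(u,T)\le r_0/2$, then Piv is independent of all the events $D$. Otherwise it is independent of all but one. By (5), both cases contribute at most $\lambda^Ck^7\epsilon^jN$ to (3). ∎

For a separated set of at most six points, let $Q_s$ denote probability or expectation for its pattern, given that all its points are core. By Lemma 7(a), adding a point changes $Q_s$ negligibly.

## 5. Proof of Proposition 5

### 5.1 First order

We use an elementary fact. If $f(n+n')=f(n)+f(n')+\mathcal O(a)$ for $n,n'\in[m,4m]$, then
$$f(n)=f(m)\,n/m+\mathcal O(a)\qquad(m\le n\le5m).\tag{7}$$
Indeed, after subtracting the linear function, $f$ is $m$-periodic up to $\mathcal O(a)$. Now use $f(2n)=2f(n)+\mathcal O(a)$ at the point of $[m,2m]$ where $|f|$, or $|\dot f|$, is largest.

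Let $\epsilon L\le s\le2L$ and $m=\lfloor s\rfloor$. Put $g_s(n)=Q_s(0\not\leftrightarrow n)$ and $\rho_s=g_s(m)=\mathcal O(\epsilon)$. By Lemma 7(b) for three points, $g_s$ is additive up to $\mathcal O(\epsilon^2)$. Using (7) and adding or subtracting multiples of $m$, we get, for $3R\le n\le\lambda^5s$,
$$g_s(n)=\rho_s\,n/s+\mathcal O(\epsilon^2),\qquad\tau_s(n)\approx\vartheta^2(1-g_s(n)).\tag{8}$$
In particular,
$$\mathrm e\,y_s=\rho_s+\mathcal O(\epsilon^2),\qquad1+x_s=K+\mathcal O(\epsilon^2)\qquad(s=L,2L).\tag{9}$$

*Proof of (i).* The bounds on $y$ and $\chi$ follow from (8), (9) and $\rho_L\ge0$.

If $0$ is core, has a shield of scale $r_0$, and does not escape $B(0,4L)$, then $D(-5L,0)$ and $D(0,5L)$ both occur, with $s=L$. Thus $\vartheta-\lambda^C\epsilon^2\le\theta_{4L}\le\theta_L\le\vartheta+C/\Lambda$. This gives the bound on $\theta_n$.

Take a grid of spacing $L/\lambda^2$. An interval of length $L$ contains a core grid point except with probability $e^{-c\lambda^2}$. Two grid points within distance $2L$ are both core but disconnected with probability at most $C|y|+\lambda^C\epsilon^2$. A union bound gives the estimate on $b_L$.

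*Proof of (ii).* Let $s\le n\le4s$. Let $\mathsf P_u$ be the event that $0$ and $n$ are disconnected in $\omega_s$ but become connected when $\{u,u+m\}$ is added. For noninteger $s$,
$$\partial_s\tau_s(n)=w_t(m)\sum_uP(\mathsf P_u).$$
Put $p^\pm=\pm\lambda^3s$. By Lemma 6(a), we may restrict to those $u$ with $|u|\le\lambda^3s/2$ for which $p^-,p^+,0,n,u,u+m$ are separated. For these, $P(\mathsf P_u)\approx\vartheta^4Q_s(\mathsf P_u)$.

Let $E_0=\{0\not\leftrightarrow n,\ p^-\not\leftrightarrow p^+\}$. Let $\phi_u$ be $0$ for $u\le0$, $1$ for $u\ge n$, and $1\{u\leftrightarrow n\}$ otherwise. Put
$$X_u=1_{\mathsf P_u}-1_{E_0}(\phi_{u+m}-\phi_u).$$
The second term telescopes, so
$$s\,\partial_s\tau_s(n)\approx K\vartheta^2\Big[Q_s(E_0)+\frac1s\sum_uQ_s(X_u)\Big].\tag{10}$$
If the six points have exactly one cut, both terms of $X_u$ indicate that it lies in $[0,n]\cap[u,u+m]$. So $X_u$ vanishes unless there are at least two cuts, and $Q_s(X_u)=\mathcal O(\epsilon^2)$. Likewise $Q_s(E_0)=g_s(n)+\mathcal O(\epsilon^2)$.

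Hence $s\,\partial_s\tau_s=K(\vartheta^2-\tau_s)+\mathcal O(\epsilon^2)$. Integrating gives
$$\rho_{s''}=(s''/s)^{1-K}\rho_s+\mathcal O(\epsilon^2)\qquad(s\le s''\le\min(2s,2L)).\tag{11}$$
Together with (9), this proves (ii).

### 5.2 Two cuts

In this subsection and the next, assume $|x|\le\epsilon^{2/3}$ and put $\rho=\mathrm ey$. Since $|\dot x|\le\epsilon N$, equations (9) and (11) give
$$K=1+\mathcal O(\epsilon^{2/3}),\qquad|\dot\vartheta|\le C\epsilon N,\qquad\rho_s=\rho+\mathcal O(\epsilon^{5/3})\quad(\epsilon L\le s\le2L).\tag{12}$$

A pattern with exactly two cuts has a left, a middle and a right part. It has *type 1* if these are three different classes, and *type 2* if the left and right parts are connected. Define
$$\mu_1(v)=\begin{cases}\mathrm e^{v-1}/v,&0<v\le1,\\1,&v\ge1,\end{cases}\qquad\mu_2=\mu_1^2-\mu_1,\qquad\sigma=\epsilon^{1/100}.$$

**Lemma 8.** *Let $L\le s\le2L$, and let $Y\subset B(0,4\lambda^3s)$ be separated, with $|Y|\le6$. Let $E_i$ be the pattern of type $i$ on $Y$ with cuts $G<G'$. If $i=2$, assume $\operatorname{dist}(G,G')\ge\lambda^4\sigma s$. Then*
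$$Q_s(E_i)=\rho^2\int_{G/s}\int_{G'/s}\mu_i(\xi'-\xi)\,d\xi'\,d\xi+\mathcal O(\epsilon^{2.01}).$$

*Proof.* Put $s'=\sigma s$ and $k=\lambda^5/\sigma$. Let $\Pi$ be the set of links inside $B(0,\lambda^4s)$ with size in $(s',s]$. By sealing, we may replace $\omega_s$ by $\omega_{s'}\cup\Pi$. Let $Z$ consist of $Y$ and the ends of the links of $\Pi$, counted with multiplicity.

Let $P^*$ be the law of $\Pi$ with each end independently labelled core with probability $\vartheta$, and with all points of $Y$ labelled core. Call a labelled configuration *regular* if:

- $Z$ is separated and $|Z|\le k$;
- each interval of length $\lambda^2s'$ in $B(0,5\lambda^3s)$ contains a core point, and at most $\lambda^3$ points of $Z$.

Regularity fails with probability at most $e^{-c\lambda^2}$. By (12), the logarithmic $t$-derivative of the density of $P^*$ is at most $C(|Z|+k)\epsilon N$ in absolute value. This is at most $N$ on regular configurations, so averaging over them preserves $\mathcal O$-estimates. By Cauchy–Schwarz and Lemma 6(a), the $\Pi$ that violate the first condition contribute negligibly.

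*Reduction to two cuts.* Condition on $\Pi$, which is independent of $\omega_{s'}$. Call a link of $\Pi$ *effective* if both its ends are core. Up to a negligible event, the other links are dead ends. So the pattern of $Y$ is obtained from the $\omega_{s'}$-pattern of $Z$ by merging classes along effective links.

If the pattern of $Z$ has at most two cuts, then $E_i$ forces one cut $H\subset G$ and one cut $H'\subset G'$. Let $q_j(H,H')$ be the $Q_{s'}$-probability that the endpoints of $H$ and $H'$ have the pattern of type $j$ with these cuts. Use Lemma 7(b) to discard three cuts, and then Lemma 7(a) to decouple the remaining core labels. This gives
$$Q_s(E_i)=E^*\Big[\sum_{H,H',j}q_j(H,H')\,1\{\text{merging turns type }j\text{ into type }i\};\ \text{regular}\Big]+\mathcal O(k^{11}\epsilon^3),$$
where the sum is over gaps $H\subset G$ and $H'\subset G'$.

Type 1 remains type 1 exactly when no effective link covers $H$ or $H'$. It becomes type 2 exactly when some effective link covers both and none covers just one. Type 2 never becomes type 1.

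*Distant cuts.* Suppose $\operatorname{dist}(H,H')\ge\lambda^3s'$. Sealing shows that $q_2\approx0$. It also shows that the events that $H$ and $H'$ are cuts are independent up to a negligible error. By Lemma 7(b), (8) and (12),
$$q_1=g_{s'}(|H|)\,g_{s'}(|H'|)+\mathcal O(k^7\epsilon^3)=\rho^2\sigma^{-2}\,\frac{|H||H'|}{s^2}+\mathcal O(\epsilon^{8/3}).$$
Up to $\mathcal O(k^2\epsilon^{8/3})$, the sum over distant pairs is therefore an integral over points $s\xi\in H$ and $s\xi'\in H'$.

Under $P^*$ the effective links form a Poisson process with weights $\vartheta^2w_t$. Let $v=\xi'-\xi\ge3\lambda^3\sigma$, which makes the two gaps distant. Up to negligible errors, the mean number of effective links covering $s\xi$ is $K\log(1/\sigma)$. The mean number covering both $s\xi$ and $s\xi'$ is
$$K\int_0^1(u-v)_+\,u^{-2}\,du=K\log\mu_1(v).$$
The two covering conditions thus have probabilities $\sigma^{2K}\mu_1^K$ and $\sigma^{2K}(\mu_1^{2K}-\mu_1^K)$. By (12), the integrand is $\rho^2(\mu_i(v)+\mathcal O(\epsilon^{2/3}\sigma^{-2}))$, as required.

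*Close cuts.* Pairs with $\operatorname{dist}(H,H')\le3\lambda^3s'$ occur only for $i=1$. There are at most $\lambda^C$ of them, all inside the interval $I$ of length $\lambda^4s'$ centred at the right end of $G$. Each has $q_1=\mathcal O(\epsilon^2)$ by Lemma 7(b). They contribute only if no effective link covers $I$, which has probability $\mathcal O(\sigma)$. Their total is $\mathcal O(\sigma\epsilon^2)$. The part $v\le3\lambda^3\sigma$ of the claimed main term obeys the same bound. ∎

### 5.3 Proof of (iii)

Let $L\le s\le2L$, $m=\lfloor s\rfloor$ and $\nu=n/s$. Write $\simeq$ for equality up to $\mathcal O(\epsilon^{2.01})$.

*The two-point function.* Let $\iota=\mathcal O(\epsilon^2)$ be the $Q_s$-probability that the points $\pm3\lambda^3s$ are connected to each other but not to $0$. Then
$$Q_s(-p\leftrightarrow p',\ p'\not\leftrightarrow0)\simeq\iota\qquad(m\le p,p'\le2\lambda^3s).\tag{13}$$
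Indeed, the two events differ only if there are three cuts, or a pattern of type 2 whose middle part has diameter at least $m$. Lemmas 7 and 8 dispose of these, since $\mu_2$ vanishes on $[1,\infty)$.

For three ordered points, the indicator that the outer two are disconnected equals the number of cuts, minus $1$ for type 1 and minus $2$ for type 2. Put
$$\kappa=\int_0^1v(\mu_1(v)-1)\,dv=\frac12-\frac1{\mathrm e}.$$
For $n,n'\in[m,4m]$ and $\nu'=n'/s$, Lemma 8 and (13) give
$$g_s(n+n')\simeq g_s(n)+g_s(n')-\rho^2(\nu\nu'+\kappa)-2\iota.$$
So (7) applies to $g_s(n)-2\iota-\kappa\rho^2+\rho^2\nu^2/2$. There is thus $\hat\rho_s=\rho+\mathcal O(\epsilon^{5/3})$ such that, for $s\le n\le4s$,
$$g_s(n)\simeq2\iota+\kappa\rho^2+\hat\rho_s\nu-\tfrac12\rho^2\nu^2,\qquad\log\tau_s(n)\simeq\log\vartheta^2-2\iota-\kappa\rho^2-\hat\rho_s\nu.\tag{14}$$
With at most two cuts among $p^-,0,n,p^+$, the event $\{0\not\leftrightarrow n\}\setminus E_0$ is a pattern of type 2 with middle part $\{0\}$ or $\{n\}$. By (13),
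$$Q_s(E_0)\simeq g_s(n)-2\iota\simeq\hat\rho_s\nu+\rho^2(\kappa-\nu^2/2).\tag{15}$$

*The correction in (10).* Measure lengths in units of $s$. Place cuts at $\xi<\xi'$ and put $v=\xi'-\xi$. The integral of $X_u$ over $u$ is as follows.

| Type | Position of the cuts | $\int X_u\,du$ |
|---|---|---|
| 1 | both in $(0,\nu)$ | $-\min(1,v)$ |
| 1 | exactly one in $(0,\nu)$ | $-(1-v)_+$ |
| 2 | exactly one in $(0,\nu)$ | $2\min(1,v)$ |

In all other cases $X_u=0$.

For type 2, $X_u\ne0$ requires the middle part to contain one of $0,n$ and one of $u,u+m$. So the distance condition of Lemma 8 fails for only $O(\lambda^4\sigma s)$ values of $u$. These contribute $\mathcal O(\sigma\epsilon^2)$ to (10), by Lemma 7(b). The corresponding main terms in Lemma 8 also contribute $\mathcal O(\sigma\epsilon^2)$, because their singularities in $u$ are logarithmic. Replacing the sum over $u$ by an integral, we obtain
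$$\frac1s\sum_uQ_s(X_u)\simeq\rho^2\Big[-\int_0^\nu(\nu-v)\min(1,v)\mu_1\,dv-2\int_0^1v(1-v)\mu_1\,dv+4\int_0^1v^2\mu_2\,dv\Big].$$
The three terms in brackets are
$$-\Big(\frac{\nu^2}2-\frac\nu{\mathrm e}+\kappa\Big),\qquad-\Big(2-\frac4{\mathrm e}\Big),\qquad2-\frac2{\mathrm e^2}-\frac4{\mathrm e}.$$
Insert this and (15) in (10), and divide by $\tau_s(n)=\vartheta^2(1-\rho\nu)+\mathcal O(\epsilon^{5/3})$. The terms in $\kappa$ and $\nu^2$ cancel, leaving
$$s\,\partial_s\log\tau_s(n)\simeq(K\hat\rho_s+\mathrm ey^2)\,\frac ns-2y^2.\tag{16}$$

Now put
$$U(s)=\log\frac{\beta\,\tau_s(2L)^2}{\tau_s(4L)},\qquad Y(s)=\frac{s}{2\mathrm eL}\log\frac{\tau_s(2L)}{\tau_s(4L)}.$$
By (14), $\mathrm eY(s)\simeq\hat\rho_s$. Also $U(s)\simeq\log(1+x_s)$ and $Y(s)\simeq y_s$ at $s=L$ and $s=2L$. By (16),
$$sU'\simeq-2y^2,\qquad sY'\simeq(1-K)Y-y^2\simeq-xy-y^2.$$
Integration over $[L,2L]$ proves (iii).

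### 5.4 Proof of (iv)

Put $d=A_1L$. Divide $\pm[d/2,d]$ into blocks of length $16L$. In each block choose an independent uniform *candidate* within distance $L$ of the centre. Let $G$ be the event that some candidate on each side is an $L$-gate. Fix $A_1$ so that $P(G^c)\le1/32$.

The event $G$ is independent of $\mathrm{Piv}(0,n;d/16)$. So $G^c$ contributes at most $\frac12\pi_{d/16}$ to $\pi_d$. The terms with $n\ge L$ contribute at most $C$.

Let $n<L$, and suppose that $G$ and $\mathrm{Piv}(0,n;d)$ occur. The gates show that $0\not\leftrightarrow n$ in $\omega_L$. Mark the candidates, and the ends in $B(0,d)$ of links of size greater than $L$. Each of $0$ and $n$ is connected in $\omega_L$ to a mark. So the edge $\{0,n\}$ is pivotal in $\omega_L$ for the connection of two marks.

The marks are independent of $\omega_L$, and two given points are both marked with probability at most $C/L^2$. By translation invariance and Russo's formula, this case contributes at most
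$$\frac CL\sum_{j\le2d}\dot\tau_L(j).$$
For $j\ge3R$, equations (8) and (9) give $\dot\tau_L(j)\le C(1+|\dot x|+|\dot y|)+\lambda^C\epsilon^2N$. For $j<3R$, Lemma 6(a) gives $\dot\tau_L(j)\le\lambda^CN$. This proves the first inequality.

Let $t=0$ and choose $n_0$ with $h(n_0)>0$. Since $\theta_*>0$ and all weights are positive, $n_0$ is connected to infinity off $0$ with positive probability. If also $0$ is isolated and no link larger than $R$ touches $B(0,r)$, then $\{0,n_0\}$ is pivotal for $0$ to be core. So $\dot\vartheta\ge c$ and $\dot K\ge c$. Now use (9). ∎

## 6. Lower bounds on non-crossing

We use Janson's inequality for increasing events $A_i$ in a product space [RW]:
$$P(\text{no }A_i\text{ occurs})\le\exp\Big(-\sum_iP(A_i)+\sum P(A_i\cap A_j)\Big).$$
The last sum is over pairs $i\ne j$ of dependent events.

**Lemma 9.** *Fix $\delta\in(0,1)$, and put $S(v)=\sum_{n\le v}(\beta\theta_{n^{1-\delta}}^2-1)/n$. Uniformly for small $|t|$,*
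$$P(\omega_L\text{ does not cross }[0,10L])\ge c_\delta\Big(\sum_{v=1}^L\frac{e^{S(L)-S(v)}}v\Big)^{-1}.$$

*Proof.* Let $e$ be an edge of length $n\le L$. Let $A_e$ be the event that $e$ is open and each of its ends escapes its ball of radius $n^{1-\delta}$ without using $e$. Let $A'_e\subset A_e$ require the escapes to use only edges of length at most $n^{1-\delta/2}$. Both events have probability
$$\beta\theta_{n^{1-\delta}}^2\,n^{-2}+O(n^{-2-\delta/2}).$$
Call a half-integer in $[4L,5L]$ *exposed* if no $A_e$ occurs with $e$ covering it. An exposed point rules out a self-avoiding crossing. By Harris' inequality, each point is exposed with probability at least $ce^{-S(L)}/L$.

Apply Janson's inequality to the events $A'_e$, for $e$ covering one of two points at distance $v\ge1$. Their probabilities sum to $\log L+S(L)+\log v+S(v)+O(1)$.

Consider a dependent pair whose longer edge has length of order $2^j$. The two edges have ends within $C2^{j(1-\delta/2)}$ of each other. The possible shorter edges have total weight $O(j+1)$, and for each of them the possible longer edges have weight $O(2^{-j\delta/2})$. So the sum over dependent pairs is bounded.

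Both points are therefore exposed with probability at most $Ce^{-S(L)-S(v)}/(Lv)$. Similarly, one point is exposed with probability at most $Ce^{-S(L)}/L$. The second moment inequality completes the proof. ∎

**Corollary 10.** *Assume Theorem 1(a), and fix $\gamma>0$. Suppose that, as $t\uparrow0$, we have $L_*(t)\to\infty$ and $\beta\theta_{L_*}^2\le1-\gamma$. Then $\chi\le L_*^{1+o(1)}$.*

*Proof.* Constants here may depend on $\delta$ and $\gamma$, but not on $t$. Put $L_1=L_*^{1/(1-\delta)}$ and $L_2=L_1^{1+\delta}$.

For $t\le0$ we have $\beta_t\theta_n(t)^2\le\beta_0\theta_n(0)^2\to1$. So $S(L_1)-S(v)\le o(\log L_1)$ for $v\le L_1$. For $L\ge v\ge L_1$ we have $S(L)-S(v)\le C-\gamma\log(L/v)$. By Lemma 9, the non-crossing probability is at least $c$ for all $L\ge L_2$.

Let $L\ge\max(n,L_2)$. With probability at least $c$, $\omega_L$ crosses neither of $\pm[3L,13L]$ and no larger link touches $B(0,13L)$. This is independent of whether $0$ escapes $B(0,n)$ in $\omega_L$. Hence
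$$\theta_{13L}\le(1-c)\theta_n+Cn/L.$$
By iteration, for each $\eta>0$ there is $n\in[L_2,C_\eta L_2]$ with $\theta_n\le\eta$.

Take $L=n/\eta$. Disjoint intervals of length $10L$ block $\omega_L$ independently, each with probability at least $c$. So the mean cluster size in $\omega_L$ is at most $2n+1+C\theta_nL\le C\eta L$. The larger links at a vertex have weight at most $C/L$. For small $\eta$, the BK inequality gives
$$\chi\le C\eta L\sum_{j\ge0}(C\eta)^j\le C_\eta L_2.$$
Let $\delta\downarrow0$. ∎

## 7. Proof of Theorem 1

Index the scales by $\ell=\log L\in(\log2)\mathbb N$, and write $\nabla f=(f_{2L}-f_L)/\log2$. Put $\zeta=1/200$. If $\epsilon\le Cv^{0.998}$, then $\lambda^C\epsilon^{2.01}=O(v^{2+\zeta})$.

### 7.1 Starting the flow; proof of (a)

Let $x_*=\beta_0\theta_*^2-1\ge0$. At $t=0$, Lemma 2 gives $\mathcal H(L,\epsilon)$ for each fixed $\epsilon$ and all large $L$. By Proposition 5(i), $y_L\to0$ and $x_L\to x_*$.

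Fix a small $\delta_1>0$, with $\delta_1<x_*$ if $x_*>0$. We require that, for small $|t|$, the inequality $\beta\theta_n^2\ge1+x_*-2\delta_1$ implies $\theta_n\ge\theta_*-\delta_0$.

Choose $\ell_0$ large, then $\ell_1\ge2\ell_0$ large, and then $|t|$ small. By continuity in $t$ we can arrange that $b_s\le\ell_0^{-2}$ for $\ell_1-\ell_0\le\log s\le\ell_1$, and that at $\ell=\ell_1$,
$$|y|\le4/\ell_0,\qquad|x-x_*|\le\delta_1/2,\qquad\theta_{2L}\ge\theta_*-\delta_0.$$
Put $\bar\ell=\ell-\ell_1+\ell_0$ and $\epsilon_\ell=\bar\ell^{-0.999}$. We claim that, as long as $x\ge-1/\bar\ell$ has held at all earlier scales from $\ell_1$ on,
$$\mathcal H(e^\ell,\epsilon_\ell)\text{ holds},\qquad|y_\ell|\le4/\bar\ell,\qquad|x_\ell-x_*|\le\delta_1.\tag{17}$$

We argue by induction. By (ii), the total change in $x$ is at most $\sum\lambda^C\epsilon_\ell^2\le\delta_1/2$. By (i), $\theta_{4L}\ge\theta_*-\delta_0$, and $b_L\le\lambda^C/\bar\ell$ at each scale reached. This gives $\mathcal H$ at the next scale, and with it the lower bound on the next $y$.

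For the upper bound, suppose first that $|x|\le\epsilon_\ell^{2/3}$. The map in (iii) is increasing in $y$, so the next $y$ is at most
$$\frac4{\bar\ell}-\frac{12\log2}{\bar\ell^2}+O(\bar\ell^{-2-\zeta})\le\frac4{\bar\ell+\log2}.$$
If $x>\epsilon_\ell^{2/3}$, the same final bound follows from (ii). This proves (17).

If $x_*>0$, then (17) keeps $x$ positive, so the induction never stops. Then $\theta(t)\ge\theta_*-\delta_0>0$ for some $t<0$, contradicting criticality. Hence $x_*=0$, which is **(a)**.

For $t\ge0$, (1) and (i) give $x\ge-\lambda^C\epsilon_\ell^2>-1/\bar\ell$. So (17) holds at all scales when $t\ge0$.

Put $a=x-y$. Wherever (17) holds and $|x|\le\epsilon_\ell^{2/3}$, part (iii) becomes
$$\nabla a=ya+O(\ell^{-2-\zeta}),\qquad\nabla y=-ay-2y^2+O(\ell^{-2-\zeta}).\tag{18}$$
Since $N\le C\ell\Delta_L$, the errors have $t$-derivatives $O(\ell^{-1-\zeta}\Delta_L)$. Also $\lambda^C\epsilon_\ell^2N\le C\ell^{-0.9}\Delta_L$. Taking the maximum over scales in (iv) therefore gives, as long as (17) holds,
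$$\Delta_L\le C\Big(1+\max_{j\le\ell}(|\dot x_j|+|\dot y_j|)\Big).\tag{19}$$

### 7.2 The critical trajectory; proof of (b)

Let $t=0$. Since $x\to0$, part (ii) gives $|x|\le C\ell^{-0.99}$. So (18) applies for large $\ell$. Since $a\to0$ and $y\ge-C\ell^{-1.9}$, solving the first equation backwards gives $a=O(\ell^{-1-\zeta})$. The bounded sequence $Y=\ell y$ then satisfies
$$\ell\,\nabla Y=Y(1-2Y)+O(\ell^{-\zeta}).$$

Suppose that $Y=O(\ell^{-\zeta})$. Then $x,y=O(\ell^{-1-\zeta})$. By (i), $b_L=o(1/\ell)$, and the function $S$ of Lemma 9 is bounded. But then that lemma gives $b_L\ge c/\ell$, a contradiction.

So $\limsup\ell^\zeta Y=\infty$. Once $\ell^\zeta Y$ is large, the drift dominates the error until $Y\ge1/4$. After that, $Y$ is attracted to $1/2$. Thus
$$a=O(\ell^{-1-\zeta}),\qquad y=\frac1{2\ell}+O(\ell^{-1-\zeta}).\tag{20}$$
By (i), $\beta_0\theta_n^2-1\sim1/(2\log n)$. With (a), this is **(b)**.

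### 7.3 Dependence on $t$

Put
$$q=y+\frac a5,\qquad u_\ell=\ell|a|+\Big|\ell y-\frac12\Big|,\qquad m_\ell=1+\max_{j\le\ell}(|\dot a_j|+|\dot q_j|).$$
Start from a large fixed scale, up to which (17) holds for small $|t|$ by continuity. While $u_\ell\le1/10$ we have $0<x\le1/\ell$, so (17)–(19) apply. Differentiating (18) gives
$$\ell\,\nabla\dot a=\tfrac12\dot a+O\big((u_\ell+\ell^{-\zeta})m_\ell\big),\qquad\ell\,\nabla\dot q=-2\dot q+O\big((u_\ell+\ell^{-\zeta})m_\ell\big).\tag{21}$$
In particular, $m_\ell\le C\ell^{1/2}\exp(C\sum_{j<\ell}u_j/j)$.

We claim that there are $C_1$ and $\eta_0>0$ such that
$$m_\ell\le C_1\ell^{1/2},\qquad u_\ell\le C\ell^{-\zeta}+3C_1|t|\ell^{3/2}\qquad\text{for }\ell\le\eta_0|t|^{-2/3}.\tag{22}$$
Induct on $\ell$, for all such $t$ at once. If $C_1\eta_0^{3/2}$ is small, the second bound at earlier scales gives $u_j\le1/10$ and $\sum u_j/j\le C$, with $C$ independent of $C_1$. This gives the first bound at $\ell$. Integrating that bound from $0$ to $t$ and using (20) gives the second.

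By (21) and (22),
$$\nabla(\ell^{-1/2}\dot a)=O(\ell^{-1-\zeta}+|t|\ell^{1/2}).\tag{23}$$
At $t=0$, therefore, $\ell^{-1/2}\dot a$ has a limit $\mathcal B$, and $\dot q=o(\ell^{1/2})$. By (iv), $\liminf\dot x>0$. Since $x=q+4a/5$, this gives $\mathcal B\ge0$.

Suppose $\mathcal B=0$, and suppose $m_\ell=O(\ell^\nu)$ with $0\le\nu\le1/2$. Solve the first equation of (21) backwards from infinity, and the second forwards. This gives $\dot a,\dot q=O(\ell^{\nu-\zeta})$. After finitely many repetitions we get $\dot x\to0$, a contradiction. Hence $\mathcal B>0$.

Fix $\eta\le\eta_0$. At each fixed scale $\dot a$ is continuous in $t$. So (20), (22) and (23) give, at $\ell=\eta|t|^{-2/3}$ and as $t\to0$,
$$a=t\,\ell^{1/2}\big(\mathcal B+O(\eta^{3/2})+o(1)\big),\qquad y=\frac{1+O(\eta^{3/2})+o(1)}{2\ell}.\tag{24}$$

### 7.4 The scaling limit

Write $\ell=|t|^{-2/3}T$ and $(a,y)=|t|^{2/3}(\mathbf a,\mathbf y)$. From $T=\eta$ on, apply Proposition 5 with $\epsilon=(|t|^{2/3})^{0.998}$. While $(\mathbf a,\mathbf y)$ stays in a fixed bounded set, (i) propagates $\mathcal H$. Part (iii) is then an Euler scheme, with vanishing step and vanishing error per unit time, for
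$$\mathbf a'=\mathbf y\mathbf a,\qquad\mathbf y'=-\mathbf a\mathbf y-2\mathbf y^2.$$
By Gronwall's inequality, the scheme follows the solution with initial data (24) on compact time intervals on which that solution is bounded.

The quantity $I=\mathbf a^2(\mathbf a+3\mathbf y)$ is conserved, and
$$\mathbf a'=\frac{I-\mathbf a^3}{3\mathbf a}.\tag{25}$$
Define $\mathcal A=(3\mathcal B^2/2)^{1/3}$. By (24), $I=\mathcal A^3+O(\eta^{3/2})+o(1)$. The initial value of $\mathbf a$ has the sign of $t$ and is of order $\eta^{1/2}$.

**Proof of (c).** For $t>0$, equation (25) gives $\mathbf a\to I^{1/3}$ and $\mathbf y\to0$ as $T\to\infty$. So $t^{-2/3}x$ is close to $I^{1/3}$ at a large fixed time $T$.

We bound the later change in $x$ using (17), which holds at all scales. For $\ell\le t^{-0.9}$ we have, inductively, $|x|\le Ct^{2/3}\le\epsilon_\ell^{2/3}$. So (iii) gives $|\nabla x|\le C\ell^{-2}$, for a total change of at most $Ct^{2/3}/T$. For $\ell>t^{-0.9}$, part (ii) bounds the total change by $Ct^{0.89}$.

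By (i), $x_\ell\to\beta\theta^2-1$. Let $t\downarrow0$, then $T\to\infty$, and then $\eta\downarrow0$. This proves (c).

**Proof of (d).** For $t<0$, equation (25) shows that $-\mathbf a$ increases to any given level $M$. Let $t\uparrow0$, and then $\eta\downarrow0$ and $M\to\infty$. The time at which the level is reached tends to
$$\int_0^\infty\frac{3v\,dv}{\mathcal A^3+v^3}=\frac{2\pi}{\sqrt3\,\mathcal A}.$$

After this time, use the unscaled variables $v=y-x$ and $f=x+2y$. Initially $v\sim M|t|^{2/3}$. By conservation of $I$, also $|f|\le v/2$ if $M$ is large.

We claim that $|f|\le v/2$ and $\mathcal H(L,v^{0.998})$ persist up to the first scale $L_*$ at which $v$ exceeds a small constant $\gamma$. Indeed, $|f|\le v/2$ gives $v/6\le y\le v/2$ and $-v\le x\le-v/2$. By (iii),
$$\nabla v=yv+O(v^{2+\zeta})\in[v^2/7,\,v^2],\qquad\nabla f=-2yf+O(v^{2+\zeta}).$$
So $v$ increases and $|f|\le v/2$ is preserved. By (i), so is $\mathcal H$.

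Since $\nabla v\ge v^2/7$, this last stage adds at most $C|t|^{-2/3}/M$ to $\ell$. At $L_*$, part (i) gives $\chi\ge cL_*$ and $\beta\theta_{L_*}^2\le1-\gamma/4$. By Corollary 10, $\log\chi\sim\log L_*$. Letting $\eta\downarrow0$ and $M\to\infty$ gives
$$|t|^{2/3}\log\chi(t)\longrightarrow\frac{2\pi}{\sqrt3\,\mathcal A}\qquad(t\uparrow0).\qquad∎$$
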